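\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\title{Sharp Non-Divergence of Unipotent Flows on Quotients of Lie Groups by Arbitrary Discrete Subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
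\maketitle

\begin{abstract}
Let $\Gamma$ be any discrete subgroup of any real Lie group $G$, and let $u_t=\exp(tU)$ with $(\ad U)^{d+1}=0$. We prove that a trajectory in $G/\Gamma$ which starts at a point of injectivity radius at least $\delta$ spends at most a proportion $C\epsilon^{1/d}$ of any time interval $[0,T]$ at points of injectivity radius less than $\epsilon\delta$. The constant $C$ depends only on $\dim G$, and the exponent is optimal for every $G$ and $U$ when $d$ is minimal. This proves a conjecture of Ratner, which Buenger and Zheng established for rank one groups and their products under restrictions on torsion. We also treat polynomial trajectories, prove a uniform dichotomy in the style of Dani, and obtain the optimal exponent in the Kleinbock--Margulis estimate for unipotent flows on the space of lattices.
\end{abstract}

\section{Background and Statements}

Throughout, $G$ is a real Lie group of dimension $n$, $\Gamma$ is a discrete subgroup, and $X=G/\Gamma$. A one-parameter subgroup $u_t=\exp(tU)$ is called unipotent if $\ad U$ is nilpotent. Margulis \cite{M} discovered that unipotent orbits in $\SL(n,\R)/\SL(n,\Z)$ do not tend to infinity. Dani \cite{D79,D84,D86} showed that they spend all but an arbitrarily small proportion of their time in a compact set, and extended this to all lattices in Lie groups. Kleinbock and Margulis \cite{KM} gave a power bound for the exceptional proportion in the space of lattices, which was refined by Kleinbock \cite{K}.

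If $X$ has infinite volume, an orbit may leave every compact set. One can still ask whether the injectivity radius degenerates along it. This notion of divergence is due to Ratner \cite[p.~230]{Rat}, and we state her question as it is formulated in \cite{BZ}. We write $G_x$ for the stabilizer of $x\in X$ and $|\cdot|$ for Lebesgue measure.

\begin{conjecture}\label{conj}
For every unipotent one-parameter subgroup $\{u_t\}$, every $x\in X$ and every $\theta>0$, some neighborhood $\mathcal N$ of the identity satisfies
$|\{t\in[0,T]:G_{u_tx}\cap\mathcal N\neq\{e\}\}|<\theta T$ for all large $T$.
\end{conjecture}

Buenger and Zheng \cite{BZ} proved this when $G$ is semisimple of real rank one and $\Gamma$ is virtually torsion free. They also treated products of rank one groups, assuming that the projections of $\Gamma$ contain no nontrivial elliptic elements, and arbitrary discrete subgroups of products of copies of $\SL(2,\mathbb C)$. In rank one their argument gives an estimate like \eqref{main} below with exponent $1/n^2$ in place of $1/d$. For arbitrary discrete subgroups of semisimple groups, Gelander, Levit and Margulis \cite{GLM} proved an analogous bound for certain random walks whose law is bi-invariant under a maximal compact subgroup. We know of no earlier proof of the conjecture for general discrete subgroups in higher rank.

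We prove the conjecture in full, with the best possible rate. Let $X_\delta$ be the set of points with injectivity radius at least $\delta$, and let $r_0>0$ be a Zassenhaus radius of $G$. Both are defined in Section~\ref{sec:prelim}, and $r_0$ does not depend on $\Gamma$.

\begin{theorem}\label{thm:main}
There is a constant $C$ depending only on $n$ with the following property. Let $\Gamma$ be any discrete subgroup of $G$, and let $u_t=\exp(tU)$ with $(\ad U)^{d+1}=0$, $d\geq1$. Then for all $0<\delta\leq r_0$, $x\in X_\delta$, $T>0$ and $0<\epsilon\leq1$,
\begin{equation}\label{main}
\big|\{t\in[0,T]:u_tx\notin X_{\epsilon\delta}\}\big|\leq C\epsilon^{1/d}\,T .
\end{equation}
\end{theorem}

Every point lies in some $X_\delta$, so Conjecture~\ref{conj} follows. For rank one groups and their products one can always take $d=4$, whatever the dimension. The dependence on $\epsilon$ cannot be improved for any group or any flow.

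\begin{proposition}\label{prop:sharp}
Suppose $(\ad U)^{d}\neq0=(\ad U)^{d+1}$ with $d\geq1$. There is $c>0$ such that for every small $\epsilon$ one can find $\Gamma$, $\delta\leq r_0$, $x\in X_\delta$ and $T>0$ for which the left side of \eqref{main} is at least $c\,\epsilon^{1/d}T$.
\end{proposition}

This concerns the estimate for all $T$. We do not determine the best exponent in the limit $T\to\infty$ with $x$ fixed, which can be larger.

The next theorem makes no assumption on the starting point. It extends the dichotomy of \cite{BZ}, which is modeled on \cite[Theorem 2.1]{D86}, to all $G$ and $\Gamma$.

\begin{theorem}\label{thm:uniform}
There is a constant $C$ depending only on $n$ such that for $\Gamma$, $u_t$, $d$ as in Theorem~\ref{thm:main}, every $x\in X$ and every $0<\delta\leq r_0$, one of the following holds.
\begin{enumerate}
\item There is $T_0$ such that \eqref{main} holds for all $T\geq T_0$ and $0<\epsilon\leq1$.
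\item There is a nontrivial closed connected abelian subgroup $L$, normalized by $\{u_t\}$, such that $L/(L\cap G_{u_tx})$ is compact, with volume independent of $t$ and at most $\delta^{\dim L}$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} is a special case of a statement about polynomial maps. The latter also covers translates $gu_tx$ and unipotent groups of any dimension.

\begin{theorem}\label{thm:poly}
Let $\phi:\R^p\to G$ be a map such that $\Ad\circ\,\phi$ is polynomial of degree at most $d$, $d\geq1$. Let $\Omega\subseteq\R^p$ be compact and convex, let $x\in X$ and $0<\delta\leq r_0$, and suppose that $\phi(s_0)x\in X_\delta$ for some $s_0\in\Omega$. Then for $0<\epsilon\leq1$,
$$\big|\{s\in\Omega:\phi(s)x\notin X_{\epsilon\delta}\}\big|\leq p\,C(n,d)\,\epsilon^{1/d}\,|\Omega| .$$
\end{theorem}

Our method also sharpens the classical estimate. Let $\lambda_1$ denote the length of a shortest nonzero vector.

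\begin{theorem}\label{thm:lattices}
Let $h:\R\to\GL(n,\R)$ have polynomial entries of degree at most $d$, $d\geq1$. Let $\Lambda\subseteq\R^n$ be a lattice, $I$ a bounded interval and $\rho>0$. Suppose that for each nonzero subgroup $\Delta$ of $\Lambda$, the supremum over $t\in I$ of the covolume of $h(t)\Delta$ is at least $\rho^{\rank\Delta}$. Then for all $\epsilon>0$,
$$\big|\{t\in I:\lambda_1(h(t)\Lambda)<\epsilon\rho\}\big|\leq C(n,d)\,\epsilon^{1/d}\,|I| .$$
\end{theorem}

The exponent supplied by \cite{KM,K} is the reciprocal of the largest degree of a \emph{minor} of $h$. For a regular unipotent subgroup of $\SL(n,\R)$ it is $1/\lfloor n^2/4\rfloor$, whereas Theorem~\ref{thm:lattices} gives $1/(n-1)$.

\begin{remark}
As in \cite{BZ}, we use a Zassenhaus neighborhood to pass to additive subgroups of the Lie algebra. There, the Bruhat decomposition shows that a single nilpotent group governs a whole excursion into the thin part. This fails in higher rank, and we use only the fact that vectors which are short \emph{at the same time} can be added, up to a bounded multiple. Sections~\ref{sec:heights} and~\ref{sec:chains} deduce the conjecture from this fact, with exponent $1/d-o(1)$. They rely on the idea of following a chain of subgroups \cite{M,KM}, and on the submodularity of covolumes with convex weights, as in \cite{Gr,EMM}; see also de Saxc\'e's proof \cite{S} of the Kleinbock--Margulis estimate. The $o(1)$ is removed in Sections~\ref{sec:fast} and~\ref{sec:end}. A subgroup whose covolume shrinks at the maximal rate towards a time $\tau$ gives an approximate eigenvector of a matrix pencil, with eigenvalue $\tau$. Since eigenvectors with distinct eigenvalues are independent, such times are rare.
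\end{remark}

\section{Notations and Preliminaries}\label{sec:prelim}

Fix a Euclidean norm on the Lie algebra $\g$ of $G$. It determines the volume on every Lie subgroup. Let $\mathfrak b_r$ be the open ball of radius $r$ about $0$, and put $B_r=\exp\mathfrak b_r$. By \cite[Theorem 8.16]{R}, $G$ has a \emph{Zassenhaus neighborhood}: a neighborhood of $e$ whose intersection with any discrete subgroup lies in a connected nilpotent Lie subgroup. Fix $r_0>0$ such that $\exp$ maps $\mathfrak b_{r_0}$ diffeomorphically onto a Zassenhaus neighborhood and $\|\ad v\|\leq1/2$ for $v\in\mathfrak b_{r_0}$. For $0<\delta\leq r_0$ put
$$X_\delta=\{x\in X:G_x\cap B_\delta=\{e\}\}.$$

The letters $C$ and $c$ denote positive constants which may change from line to line. In this section they depend only on the dimensions and degrees involved.

For a discrete subgroup $\Delta$ of a Euclidean space, $\|\Delta\|$ is its covolume in its span. Thus $\|\Delta\|=\|v_1\wedge\dots\wedge v_k\|$ for any basis of $\Delta$, and $\|\{0\}\|=1$. We use the following standard facts, in which $k=\rank\Delta\geq1$.
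\begin{enumerate}
\item[(G1)] $\lambda_1(\Delta)\leq\sqrt k\,\|\Delta\|^{1/k}$, by Minkowski's theorem.
\item[(G2)] $\Delta$ has a basis with $\prod\|v_i\|\leq C\|\Delta\|$. Consequently $\|v_i\|\leq C\|\Delta\|/\lambda_1(\Delta)^{k-1}$, and $\lambda_1(\bigwedge^j\Delta)\geq c\,\lambda_1(\Delta)^j$ for $1\leq j\leq k$.
\item[(G3)] If $\Delta+\Delta'$ is discrete, then $\|\Delta\cap\Delta'\|\,\|\Delta+\Delta'\|\leq\|\Delta\|\,\|\Delta'\|$ (see \cite{Gr,EMM}).
\end{enumerate}

For a polynomial map $P$ from $\R$ to a Euclidean space, write $\|P\|_Y=\sup_{t\in Y}\|P(t)\|$. Let $P$ and $Q$ have degree at most $\nu$, let $J$ be a bounded interval, and let $Y\subseteq J$ have positive measure. The inequalities of Remez and Markov, applied to linear functionals of $P$, give
\begin{equation}\label{remez}
\|P\|_J\leq\big(4|J|/|Y|\big)^{\nu}\|P\|_Y,\qquad \|P^{(j)}\|_J\leq C|J|^{-j}\|P\|_J .
\end{equation}
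By the first of these, $\|P(t)\|\geq c\|P\|_J$ on two thirds of $J$, and likewise for $Q$. Hence
\begin{equation}\label{product}
\|P\|_J\|Q\|_J\leq C\sup_{t\in J}\|P(t)\|\,\|Q(t)\| .
\end{equation}

Let $V$ be a Euclidean space of dimension $n$, and let $h:\R\to\GL(V)$ have polynomial entries of degree at most $d$. For a discrete subgroup $\Delta$ of $V$ put $\|h\Delta\|_Y=\sup_{t\in Y}\|h(t)\Delta\|$. The function $\|h(t)\Delta\|$ is the norm of a polynomial map of degree at most $d\rank\Delta$.

\begin{theorem}[{\cite[Theorem 5.2]{KM}, \cite{K}}]\label{thm:KM}
Let $\Delta\neq0$ be a discrete subgroup of $V$, $J$ a bounded interval and $\rho>0$. If $\|h\Delta'\|_J\geq\rho^{\rank\Delta'}$ for every subgroup $\Delta'$ of $\Delta$, then for all $\epsilon>0$,
$$|\{t\in J:\lambda_1(h(t)\Delta)<\epsilon\rho\}|\leq C\epsilon^{1/(nd)}|J| .$$
\end{theorem}

The cited theorem is stated for $\Z^k$. To obtain this form, apply it to $\rho^{-1}(H(t)^{\mathsf T}H(t))^{1/2}$, where the columns of $H(t)$ are the images under $h(t)$ of a basis of $\Delta$.

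\section{Virtual Linearization in an Arbitrary Lie Group}\label{sec:lin}

The two lemmas of this section are essentially classical. For the first see \cite{KaM}. For the second see \cite[Chapter 6]{Se}, and \cite[Lemma 3.5]{BZ} for groups of step two. We include proofs of the forms we need.

\begin{lemma}\label{lem:zass}
If $v_1,\dots,v_p\in\mathfrak b_{r_0}$ and the elements $\gamma_i=\exp v_i$ lie in a discrete subgroup, then $v_1,\dots,v_p$ generate a nilpotent subalgebra of $\g$.
\end{lemma}

\begin{proof}
The $\gamma_i$ lie in a connected nilpotent Lie subgroup $N$. Let $\mathfrak n^1\supseteq\mathfrak n^2\supseteq\cdots$ be the lower central series of its Lie algebra $\mathfrak n^1$, and put $\mathfrak n^0=\mathfrak n^1+\sum\R v_i$. Since $\|\ad v_i\|\leq1/2$, the operator $\ad v_i=\log\Ad\gamma_i$ is a convergent power series in $\Ad\gamma_i-1$ without constant term. It therefore maps $\mathfrak n^j$ into $\mathfrak n^{j+1}$ for $j\geq1$. In particular $[\mathfrak n^1,\mathfrak n^0]\subseteq\mathfrak n^1$, so $\Ad N$ preserves $\mathfrak n^0$ and acts trivially on $\mathfrak n^0/\mathfrak n^1$. The same power series now shows that $\ad v_i$ maps $\mathfrak n^0$ into $\mathfrak n^1$. Thus $[\mathfrak n^0,\mathfrak n^j]\subseteq\mathfrak n^{j+1}$ for all $j\geq0$, and $\mathfrak n^0$ is a nilpotent subalgebra.
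\end{proof}

A nilpotent Lie algebra $\mathfrak h$ is a group under the Baker--Campbell--Hausdorff product $*$. The $j$-th power of $v$ in this group is $jv$. If $\mathfrak h\subseteq\g$, then $\exp:(\mathfrak h,*)\to G$ is a homomorphism.

\begin{lemma}\label{lem:malcev}
There is a positive integer $M=M(n)$ such that, if $\mathfrak h$ is nilpotent of dimension at most $n$ and $S$ is a subgroup of $(\mathfrak h,*)$, then $M(v_1+\dots+v_p)\in S$ for all $p$ and all $v_i\in S$.
\end{lemma}

\begin{proof}
Let $A_j$ be the additive group generated by the brackets of length at least $j$ in elements of $S$. Then $S\subseteq A_1$, $[A_i,A_j]\subseteq A_{i+j}$ and $A_{n+1}=0$. There is a positive integer $q=q(n)$ with the following two properties.
\begin{enumerate}
\item[(a)] For all $p$ and $x_i\in\mathfrak h$, the element $q(x_1*\dots*x_p-\sum x_i)$ is an integer combination of brackets in the $x_i$ of lengths between $2$ and $n$.
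\item[(b)] If $w$ is a bracket of length $j\leq n$ in elements of $S$, and $g\in S$ is the corresponding iterated group commutator, then $q(g-w)\in A_{j+1}$.
\end{enumerate}
In (a), $q$ is independent of $p$ because each term involves at most $n$ variables, and can be computed by setting the others equal to zero.

Put $M_j=q^{(n+2)(n+1-j)}$. We show by downward induction that $M_jA_j\subseteq S$, starting from $j=n+1$. Let $a\in A_j$. Modulo $A_{j+1}$, it is a signed sum of brackets of length $j$. Let $g\in S$ be the $*$-product of the corresponding group commutators, with the same signs. By (a) and (b), $b=a-g$ lies in $q^{-n-1}A_{j+1}$, so $M_jb\in qM_{j+1}A_{j+1}$. Consider
$$z=(-M_jg)*(M_jg+M_jb).$$
By (a), $z-M_jb$ is $q^{-1}$ times an integer combination of brackets in $M_jg$ and $M_jb$, each containing $M_jb$. Hence $z\in M_{j+1}A_{j+1}\subseteq S$, and $M_ja=(M_jg)*z\in S$. Take $M=M_1$.
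\end{proof}

\begin{definition}\label{def:local}
Let $h:\R\to\GL(V)$, let $M$ be a positive integer and let $\rho>0$. A set $\Lambda\subseteq V$ is an \emph{$(M,\rho)$-local lattice for $h$} if
\begin{enumerate}
\item $\Z\Lambda\subseteq\Lambda$, and $0$ is an isolated point of $\Lambda$;
\item $M(v_1+\dots+v_p)\in\Lambda$ whenever $v_1,\dots,v_p\in\Lambda$ and $\max_i\|h(t)v_i\|<\rho$ for some $t\in\R$.
\end{enumerate}
We write $\cA=\cA(\Lambda)$ for the family of nonzero additive subgroups of $V$ contained in $\Lambda$. All of them are discrete.
\end{definition}

For $x\in X$ put $\Lambda_x=\{v\in\g:\exp v\in G_x\}$. This set is closed, and $\Lambda_{gx}=\Ad(g)\Lambda_x$. For $\delta\leq r_0$ we have $x\in X_\delta$ if and only if $\Lambda_x\cap\mathfrak b_\delta=\{0\}$.

\begin{proposition}\label{prop:local}
For every $x\in X$, every map $\phi:\R\to G$ and every $\rho\leq r_0$, the set $\Lambda_x$ is an $(M(n),\rho)$-local lattice for $\Ad\circ\,\phi$.
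\end{proposition}

\begin{proof}
The first condition is clear. For the second, replace $x$ by $\phi(t)x$, so that $v_i\in\Lambda_x\cap\mathfrak b_{r_0}$. By Lemma~\ref{lem:zass} the $v_i$ lie in a nilpotent subalgebra $\mathfrak h$. Apply Lemma~\ref{lem:malcev} to the subgroup $\Lambda_x\cap\mathfrak h$ of $(\mathfrak h,*)$.
\end{proof}

\section{Non-Divergence: Local Lattices}\label{sec:local}

All our upper bounds come from the following theorem. A lattice is a $(1,\rho)$-local lattice for every $h$ and $\rho$, so it contains Theorem~\ref{thm:lattices}.

\begin{theorem}\label{thm:local}
Let $\dim V=n$, let $h:\R\to\GL(V)$ have polynomial entries of degree at most $d$, $d\geq1$, and let $\Lambda$ be an $(M,\rho)$-local lattice for $h$. Let $I$ be a bounded interval such that $\|h\Delta\|_I\geq\rho^{\rank\Delta}$ for all $\Delta\in\cA$. Then for all $\epsilon>0$,
$$\big|\{t\in I:\|h(t)v\|<\epsilon\rho\text{ for some }v\in\Lambda\setminus\{0\}\}\big|\leq C(n,d,M)\,\epsilon^{1/d}\,|I| .$$
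\end{theorem}

After rescaling $h$ and the variable, we may assume that $\rho=1$ and $I=[0,1)$. In this section constants depend only on $n,d,M$ unless we say otherwise, and logarithms are to base $2$. Dyadic intervals are half-open subintervals of $I$.

\subsection{Heights of dyadic intervals}\label{sec:heights}

For $\Delta\in\cA$ of rank $k$ and $Y\subseteq I$ put
$$\psi_\Delta(Y)=-\frac1{kd}\log\|h\Delta\|_Y .$$
By hypothesis $\psi_\Delta(I)\leq0$. If $J$ is an interval and $Y\subseteq J$ has positive measure, then \eqref{remez} gives
\begin{equation}\label{speed}
\psi_\Delta(J)\leq\psi_\Delta(Y)\leq\psi_\Delta(J)+\log(|J|/|Y|)+2 .
\end{equation}
Call a subspace $E$ \emph{rational} if it is the span of some $\Delta\in\cA$, and let $\psi_E$ be the supremum of the functions $\psi_\Delta$ over these $\Delta$. They differ from one another by constants, so $\psi_E$ differs from each of them by a constant and satisfies \eqref{speed}.

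Let $\beta\geq1$ be an integer, to be fixed in Lemma~\ref{lem:chain}. For an integer $K\geq0$ put
$$\psi^K_E=\psi_E-\beta K(n-\dim E).$$
Define an integer valued function $\Psi_K$ on dyadic intervals recursively. Set $\Psi_K(I)=0$. If $J$ is a half of $\hat J$, set $\Psi_K(J)=\Psi_K(\hat J)+1$ when some rational $E$ has $\psi^K_E(J)\geq\Psi_K(\hat J)+1$, and $\Psi_K(J)=\Psi_K(\hat J)$ otherwise. We call $\Psi=\Psi_0$ the \emph{height}.

\begin{lemma}\label{lem:heights}
Let $J$ be a dyadic interval.
\begin{enumerate}
\item[(a)] $\psi^K_E(J)\leq\Psi_K(J)+3$ for every rational $E$.
\item[(b)] If $\Psi_K(J)\geq1$, then $\psi_E^K(J)\geq\Psi_K(J)$ for some rational $E$.
\item[(c)] $|\Psi_K(J)-\Psi(J)|\leq\beta nK+3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J_1\supseteq J$ be the smallest dyadic interval which equals $I$ or has the same value of $\Psi_K$ as its parent. Then $\psi_E^K(J_1)\leq\Psi_K(J_1)+1$ and $\Psi_K(J)=\Psi_K(J_1)+\log(|J_1|/|J|)$, so (a) follows from \eqref{speed}. For (b), take the subspace responsible for the last increase of $\Psi_K$ on the way from $I$ to $J$. Part (c) follows from (a) and (b).
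\end{proof}

A \emph{step} is the passage from a dyadic interval to one of its halves. It is \emph{flat} if $\Psi$ does not change. For dyadic $J'\subseteq J$ let $F(J,J')$ be the number of flat steps from $J$ to $J'$. Define the \emph{weight} $\mu(J)=2^{\Psi(J)}|J|$, so that
\begin{equation}\label{weight}
\mu(J')=2^{-F(J,J')}\mu(J).
\end{equation}
The weight of a family is the sum of the weights of its members. For an integer $b\geq0$ let $\cS_b$ be the family of maximal dyadic intervals of height $b$, and let $\cS_b(J)$ consist of those contained in $J$. If $\Psi(J)\geq b$, then $J[b]$ denotes the member of $\cS_b$ containing $J$. Our goal is to bound $\mu(\cS_\ell)$ independently of $\ell$.

The second condition of Definition~\ref{def:local} enters only through the next lemma. It allows us to add subgroups which are nearly extremal on the same interval.

\begin{lemma}\label{lem:merge}
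There is a constant $C_0$ with the following property. Let $J\subseteq I$ be an interval, $W\geq1$ and $y\geq C_0W$, and suppose that $\psi_\Delta(J)\leq y$ for all $\Delta\in\cA$. Let $\Delta_1,\dots,\Delta_N\in\cA$, with $N\leq2^n$, satisfy $\psi_{\Delta_i}(J)\geq y-W$. Then $\Delta_*=M(\Delta_1+\dots+\Delta_N)$ belongs to $\cA$, and $\lambda_1(h(t_*)\Delta_*)\geq c2^{-dy}$ for some $t_*\in J$.
\end{lemma}

\begin{proof}
Theorem~\ref{thm:KM} applies to every $\Delta\in\cA$ with $\rho=2^{-dy}$. So there is $c>0$ such that, for each $\Delta\in\cA$, we have $\lambda_1(h(t)\Delta)\geq c2^{-dy}$ outside a subset of $J$ of measure $2^{-n-1}|J|$. Choose $t$ at which this holds for all the $\Delta_i$. If $\Delta_i$ has rank $k$, then by (G2) the group $h(t)\Delta_i$ has a basis of vectors of length at most
$$C\,2^{-dk(y-W)}\,2^{d(k-1)y}\leq C\,2^{-d(y-nW)} .$$
This is less than $1$ if $C_0$ is large. Every element of $\Delta_1+\dots+\Delta_N$ is therefore a sum of vectors $v\in\Lambda$ with $\|h(t)v\|<1$, and so $\Delta_*\in\cA$. The last assertion is the first observation applied to $\Delta_*$.
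\end{proof}

\subsection{Chains of rational subspaces}\label{sec:chains}

\begin{lemma}\label{lem:chain}
One can choose $\beta$ and a positive integer $C_1$ so that the following holds for all $K\geq1$. We have $|\Psi_K-\Psi|\leq C_1K$. If $y\geq C_1K$ and $\Psi_K(J)\leq y+K$, then at most $n$ rational subspaces satisfy $\psi_E^K(J)\geq y-K$.
\end{lemma}

\begin{proof}
Given $\beta$, take an integer $C_1\geq\max(C_0,1)(\beta n+6)$. The first assertion is then Lemma~\ref{lem:heights}(c). For the second, we show that any two such subspaces $E,E'$ are nested. Put $k=\dim E$, $k'=\dim E'$, $p=\dim(E\cap E')$ and $q=k+k'-p$.

Choose $\Delta,\Delta'\in\cA$ spanning $E,E'$, with $\psi_\Delta\geq\psi_E-1$ and $\psi_{\Delta'}\geq\psi_{E'}-1$. By Lemma~\ref{lem:heights}(a), we may apply Lemma~\ref{lem:merge} with $y+K+3+\beta nK$ in place of $y$ and with $W=(\beta n+6)K$. Thus $M(\Delta+\Delta')\in\cA$. In particular $\Delta+\Delta'$ is discrete, so $\Delta\cap\Delta'$ spans $E\cap E'$. By (G3) and \eqref{product},
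$$k\psi_E(J)+k'\psi_{E'}(J)\leq p\,\psi_{E\cap E'}(J)+q\,\psi_{E+E'}(J)+C ,$$
where $C$ does not depend on $\beta$, and the first term on the right is absent if $p=0$. We have $\psi^K\geq y-K$ for the subspaces on the left and $\psi^K\leq y+K+3$ for those on the right. Therefore
$$2\beta K(k-p)(k'-p)=\beta K(p^2+q^2-k^2-k'^2)\leq2n(2K+3)+C .$$
If $\beta$ is large enough, this forces $p=k$ or $p=k'$.
\end{proof}

\begin{lemma}\label{lem:stage}
Let $K\geq4$, $\Psi_K(J)=y\geq C_1K$ and $0\leq f\leq K$. Among the maximal dyadic subintervals $J'$ of $J$ with $\Psi_K(J')=y+K$, those with $|J'|\leq2^{-K-f}|J|$ have total length at most $C2^{-K-f}|J|$. For $f=0$ this includes all of them.
\end{lemma}

\begin{proof}
The last sentence holds because $\Psi_K$ increases by at most $1$ in each step. For each $J'$ choose $E$ with $\psi_E^K(J')\geq y+K$. Let $J^*$ be the largest dyadic interval with $J'\subseteq J^*\subseteq J$ and $\psi^K_E(J^*)\geq y-K$. We say that $J'$ is attached to the pair $(E,J^*)$.

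Suppose the intervals of finitely many distinct pairs have a common point. By maximality, their subspaces are distinct. On the smallest of these intervals all the subspaces satisfy $\psi_E^K\geq y-K$, while $\Psi_K\leq y+K$. By Lemma~\ref{lem:chain} there are at most $n$ such pairs. Hence the sum of $|J^*|$ over all pairs is at most $n|J|$.

Consider a pair with $J^*\neq J$, and let $Y$ be the union of the intervals attached to it. Then $\psi_E^K(Y)\geq y+K$, while $\psi^K_E<y-K$ on the parent of $J^*$. By \eqref{speed}, $|Y|\leq8\cdot2^{-2K}|J^*|$. These pairs contribute at most $8n2^{-2K}|J|$ in total.

There remain at most $n$ pairs $(E,J)$. For such a pair, the set $Z=\{t\in I:\psi_E^K(\{t\})\geq y+K\}$ is a sublevel set of a polynomial of degree at most $2nd$. So it has at most $2nd$ boundary points in $I$. Let $J'$ be attached to the pair, and let $J''\subseteq J$ be the dyadic interval four steps above $J'$. If $J''\subseteq Z$, then $\Psi_K(J'')\geq y+K-3$ by Lemma~\ref{lem:heights}(a), and $\Psi_K$ increases at each subsequent step until it reaches $y+K$. This contradicts the maximality of $J'$. As $J'\subseteq Z$, the interval $J''$ contains a boundary point of $Z$. Thus at most $32nd$ intervals of any given length are attached to the pair, and summing a geometric series finishes the proof.
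\end{proof}

\begin{proposition}\label{prop:rough}
Let $J\in\cS_a$.
\begin{enumerate}
\item[(i)] For every $\ell\geq0$ we have $\mu(\cS_{a+\ell}(J))\leq2^{C\sqrt\ell}\mu(J)$.
\item[(ii)] For every positive integer $A$ there are an integer $m$ and constants $C,c>0$, depending also on $A$, with the following property. Let $W$ be a positive integer and $L=AW$. The intervals $J'\in\cS_{a+mL}(J)$ such that
$$F\big(J'[a+(i-1)L],\,J'[a+iL]\big)>W\qquad(i=1,\dots,m)$$
have total weight at most $C2^{-cW}\mu(J)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $K\geq4$ and suppose that $N=\lfloor\ell/K\rfloor-2C_1$ is nonnegative. Put $y_j=a+(C_1+j)K$ for $0\leq j\leq N$. For $J'\in\cS_{a+\ell}(J)$ we have $\Psi_K(J)\leq y_0$ and $\Psi_K(J')\geq y_N$. Let $J'_j$ be the largest dyadic interval between $J'$ and $J$ with $\Psi_K=y_j$. Call the passage from $J'_{j-1}$ to $J'_j$ the $j$-th \emph{stage}.

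Let $0\leq f\leq K$, and prescribe a set of $m'$ stages. Apply Lemma~\ref{lem:stage} to each stage in turn, and note that $\ell-NK\leq(2C_1+1)K$. We find that the $J'$ for which every prescribed stage has at least $K+f$ steps have total weight at most
\begin{equation}\label{stages}
2^{\ell}(C2^{-K})^N2^{-m'f}\mu(J)\leq C^N2^{(2C_1+1)K-m'f}\mu(J).
\end{equation}

For (i), the case $\ell=0$ is trivial. Otherwise take $K=\lceil\sqrt\ell\,\rceil+3$ and $m'=0$. If $N<0$, the trivial bound $2^\ell\mu(J)$ suffices.

For (ii), put $m'=4A(C_1+1)$, $m=2m'+1$, $\ell=mL$ and $K=\lfloor W/(8C_1+8)\rfloor$. We may assume $K\geq4$, since otherwise $W$ is bounded. Let $J'$ be as in the statement, and let $i$ be even with $2\leq i\leq m-1$. Let $j$ be the largest index with $y_j\leq a+(i-1)L-C_1K$, and let $j'$ be the smallest with $y_{j'}>a+iL+C_1K$. Both exist, because $(C_1+1)K\leq W/8\leq L/8$. Since $|\Psi_K-\Psi|\leq C_1K$, we have
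$$J'_j\supseteq J'[a+(i-1)L]\supseteq J'[a+iL]\supseteq J'_{j'} .$$
So there are more than $L+W$ steps from $J'_j$ to $J'_{j'}$, whereas $(j'-j)K\leq L+W/4$. One of the stages in between therefore has at least
$$K\,\frac{A+1}{A+1/4}\geq K+\frac{K}{2A}$$
steps. The ranges $[y_j,y_{j'}]$ for different even $i$ are disjoint, so there are at least $m'$ such stages. Sum \eqref{stages}, with $f=K/(2A)$, over the at most $2^N$ possible sets of stages. The result is at most $(2C)^N2^{-K}\mu(J)$, and $N\leq mAW/K$ is bounded in terms of $A$.
\end{proof}

\subsection{Intervals of nearly maximal growth}\label{sec:fast}

Let $D$ be a large integer, fixed in the next lemma, and let $W$ be a positive integer. For dyadic $J'\subseteq J$, we say that $J'$ is \emph{$W$-persistent in $J$} if some dyadic $J''\subseteq J'$ with $|J''|=2^{-DW}|J'|$ satisfies $F(J,J'')\leq W$.

\begin{lemma}\label{lem:persistent}
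If $D$ is large enough, the following holds for all $W\geq1$ and $y\geq DW$.
\begin{enumerate}
\item[(i)] If $\Psi(J)=y$, at most $2^{n+1}$ dyadic intervals of any given length are $W$-persistent in $J$.
\item[(ii)] Each point lies in at most $2^nDW$ dyadic intervals of height $y$ which are $W$-persistent in themselves.
\end{enumerate}
\end{lemma}

\begin{proof}
The constants $C,c$ in this proof do not depend on $D$. To $\Delta\in\cA$ with basis $v_1,\dots,v_k$ we associate the polynomial
$$P(t)=2^{\nu y}\,h(t)v_1\wedge\dots\wedge h(t)v_k,\qquad \nu=kd .$$
It has degree at most $\nu$, and $\|P\|_Y=2^{\nu(y-\psi_\Delta(Y))}$.

\smallskip
\emph{Step 1: the leading term dominates.} Suppose that $\Psi(J)=y$, $F(J,J'')\leq W$ and $s=|J''|/|J|\leq2^{-DW}$. Then $\Psi(J'')\geq y+\log(1/s)-W$. By Lemma~\ref{lem:heights}(b), some $\Delta\in\cA$ has $\psi_\Delta(J'')\geq y+\log(1/s)-W-1$. We call $\Delta$ a \emph{witness} for $J''$. By \eqref{speed} and Lemma~\ref{lem:heights}(a),
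\begin{equation}\label{witness}
y-W-3\leq\psi_\Delta(J)\leq y+3 .
\end{equation}
Its polynomial satisfies $\|P\|_{J''}\leq(2^{W+1}s)^\nu$ and $\|P\|_J\geq2^{-3\nu}$. Fix $\tau\in J''$ and expand
$$P(t)=z\,(t-\tau)^\nu+\sum_{j<\nu}p_j\,(t-\tau)^j .$$
Markov's inequality \eqref{remez} on $J''$ gives the upper bounds in
\begin{equation}\label{taylor}
\|p_j\|\,|J|^j\leq2^{CW}s\quad(j<\nu),\qquad c\leq\|z\|\,|J|^\nu\leq2^{CW} .
\end{equation}
The lower bound follows from $\|P\|_J\geq2^{-3\nu}$ when $D$ is large.

\smallskip
\emph{Step 2: a small integer relation.} Suppose that $\Psi(J)=y$, and that we are given a list of $2^n$ members of $\cA$ with $\psi_\Delta(J)\geq y-W-3$. Repetitions are allowed. Since $\sum_{k\geq1}\binom nk<2^n$, for some $k$ more than $\binom nk$ of them have rank $k$. Their polynomials are linearly dependent. Let $P_1,\dots,P_N$ be a minimal dependent subfamily, so that $2\leq N\leq2^n$.

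If $D\geq7C_0$, Lemma~\ref{lem:merge} applies to the corresponding subgroups with $y+3$ and $W+6$ in place of $y$ and $W$. It provides $\Delta_*$ and $t_*\in J$. The vectors $P_i(t_*)$ lie in the discrete group $2^{\nu y}\bigwedge^k(M^{-1}h(t_*)\Delta_*)$, whose nonzero vectors have length at least $c$ by (G2). As $h(t_*)$ is invertible, the $P_i(t_*)$ satisfy the same linear relations as the $P_i$. So they generate a discrete group of rank $N-1$, whose covolume is at least $c$ by (G1). Since $\|P_i(t_*)\|\leq2^{CW}$, any $N-1$ of them generate a subgroup of index at most $2^{CW}$. By Cramer's rule these indices, with suitable signs, are the coefficients of a relation. Thus there are integers $a_i$ with
\begin{equation}\label{relation}
\sum_{i=1}^Na_iP_i=0,\qquad1\leq|a_i|\leq2^{CW},\qquad\|P_2(t_*)\wedge\dots\wedge P_N(t_*)\|\geq c .
\end{equation}
The last wedge product is taken in the exterior algebra of $\bigwedge^kV$.

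\smallskip
\emph{Proof of (i).} If (i) fails, we can choose $2^n$ pairwise non-adjacent intervals of the same length which are $W$-persistent in $J$. Their subintervals $J''$ have a common length $s|J|$. Apply Step 2 to their witnesses, and write $z_i,\tau_i$ for the data of Step 1. Change the variable so that $J=[0,1)$. Then $|\tau_1-\tau_2|\geq2^{DW}s$.

Compare the coefficients of $t^\nu$ and of $t^{\nu-1}$ in the relation \eqref{relation}. By \eqref{taylor},
$$\sum a_iz_i=0,\qquad\Big\|\sum a_i\tau_iz_i\Big\|\leq2^{CW}s .$$
Hence $\|\sum_{i\geq2}a_i(\tau_i-\tau_1)z_i\|\leq2^{CW}s$. Taking the wedge product with $z_3\wedge\dots\wedge z_N$ (with $1$ if $N=2$), we get
$$|\tau_2-\tau_1|\;\|z_2\wedge\dots\wedge z_N\|\leq2^{CW}s .$$
On the other hand, $P_i(t_*)$ is within $2^{CW}s$ of $(t_*-\tau_i)^\nu z_i$, and $|t_*-\tau_i|\leq1$. So \eqref{relation} gives $\|z_2\wedge\dots\wedge z_N\|\geq c-2^{CW}s\geq c/2$ when $D$ is large. It follows that $2^{DW}\leq2^{CW}$, which is false for large $D$.

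\smallskip
\emph{Proof of (ii).} If (ii) fails, there are $2^n$ nested intervals of height $y$, each $W$-persistent in itself, whose lengths differ pairwise by factors of at least $2^{DW}$. By \eqref{witness} and \eqref{speed}, all their witnesses satisfy $\psi_\Delta\geq y-W-3$ on the smallest interval. Step 2 gives $\sum a_iz_i=0$. Let $J_1,\dots,J_N$ be the intervals involved in this relation, with $J_1$ the smallest. By \eqref{taylor},
$$c\,|J_1|^{-\nu}\leq\|z_1\|\leq\sum_{i\geq2}|a_i|\,\|z_i\|\leq2^{CW}\big(2^{DW}|J_1|\big)^{-\nu},$$
which is again false for large $D$.
\end{proof}

From now on $A=2D$. We call $J'\in\cS_b$ \emph{$W$-fast} if it contains some $J''\in\cS_{b+AW}$ with $F(J',J'')\leq W$.

\begin{lemma}\label{lem:fast}
Let $W$ be a positive integer, $AW\leq a\leq b$ and $J\in\cS_a$.
\begin{enumerate}
\item[(i)] For $f\geq0$, the $W$-fast intervals $J'\in\cS_b(J)$ with $f\leq F(J,J')\leq W$ have total weight at most $C2^{-f}\mu(J)$.
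\item[(ii)] The $W$-fast intervals $J'\in\cS_b(J)$ with $F(J,J')\geq W$ have total weight at most $CW2^{-W+C\sqrt{b-a}}\mu(J)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J'\in\cS_b$ be $W$-fast, and let $J^*$ be dyadic with $J'\subseteq J^*\subseteq J$ and $F(J^*,J')\leq W$. Then both $J'$ and $J^*$ are $2W$-persistent in $J^*$, and $\Psi(J^*)\geq2DW$. The length of $J'$ is determined by $J^*$, $b$ and $F(J^*,J')$. By Lemma~\ref{lem:persistent}(i), at most $2^{n+1}$ intervals $J'$ correspond to a given $J^*$ and a given value of $F(J^*,J')$. Taking $J^*=J$ and using \eqref{weight}, we obtain (i).

For (ii), choose for each $J'$ such an interval $J^*$ with $F(J^*,J')=W$. The $J'$ assigned to one $J^*$ have total weight at most $2^{n+1}2^{-W}\mu(J^*)$. The intervals $J^*$ of height $y\in[a,b]$ lie in the union of $\cS_y(J)$. By Lemma~\ref{lem:persistent}(ii) they cover each point at most $CW$ times. The total weight is thus at most $CW2^{-W}\sum_{y=a}^b\mu(\cS_y(J))$, and Proposition~\ref{prop:rough}(i) applies.
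\end{proof}

We can now show that flat steps cost an exponential factor, provided that they occur neither at a very small height nor at the very end.

\begin{proposition}\label{prop:gain}
For every $0<\kappa<1$ there are $C,c>0$, depending also on $\kappa$, with the following property. Let $a,b,\ell$ be integers with $\ell\geq1$ and $\kappa\ell\leq a\leq b\leq a+(1-\kappa)\ell$, and let $J\in\cS_a$. Then the intervals $J'\in\cS_{a+\ell}(J)$ with $F(J,J'[b])\geq\kappa\ell$ have total weight at most $C2^{-c\ell}\mu(J)$.
\end{proposition}

\begin{proof}
Take $m$ from Proposition~\ref{prop:rough}(ii), and put $W=\lfloor\kappa\ell/(mA)\rfloor$. We may assume $W\geq1$. For $0\leq i\leq m$ let $b_i=a+\ell-(m-i)AW$, so that $b_i\geq b$.

Consider first the $J'$ with $F(J'[b_{i-1}],J'[b_i])>W$ for all $i=1,\dots,m$. Apply part (i) of Proposition~\ref{prop:rough} between heights $a$ and $b_0$, and part (ii) between $b_0$ and $a+\ell$. Their total weight is at most $C2^{C\sqrt\ell-cW}\mu(J)$.

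For any other $J'$, some $J'[b_i]$ with $i<m$ is $W$-fast. Moreover $F(J,J'[b_i])\geq\kappa\ell\geq W$ and $a\geq AW$. Apply Lemma~\ref{lem:fast}(ii) between heights $a$ and $b_i$, and Proposition~\ref{prop:rough}(i) between $b_i$ and $a+\ell$. The total weight is at most $CmW2^{C\sqrt\ell-W}\mu(J)$. Since $W\geq c\ell$, both bounds are of the required form.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}\label{sec:end}

We claim that
\begin{equation}\label{goal}
\mu(\cS_\ell)\leq C\qquad\text{for all }\ell\geq0 .
\end{equation}
We may assume $\ell\geq4A$. For $J'\in\cS_\ell$ abbreviate $F(J'[a],J'[b])$ to $F(a,b)$. Let $W$ range over the powers $1,2,4,\dots$ with $4AW\leq\ell$, and write $L=AW$. The \emph{type} of $J'$ is the least such $W$ with
$$F(L,\ell-L)\leq W,$$
if there is one.

We estimate weights by cutting the range of heights $[0,\ell]$ into segments and multiplying the bounds for the segments. This is legitimate because each bound is uniform in the interval at which its segment starts. Proposition~\ref{prop:gain} is always used with $\kappa=1/(12A)$.

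Suppose that $J'$ has no type, and take the largest $W$. Then $L>\ell/8$ and $F(L,\ell-L)>W$. Use Proposition~\ref{prop:rough}(i) on $[0,L]$, and Proposition~\ref{prop:gain} on $[L,\ell]$ with $b=\ell-L$. These $J'$ have total weight at most $C2^{C\sqrt\ell-c\ell}\leq C$.

If $J'$ has type $W$, then $J'[\ell-2L]$ is $W$-fast and $F(L,\ell-2L)\leq W$. So Lemma~\ref{lem:fast}(i) is available on $[L,\ell-2L]$ and on $[2L,\ell-2L]$. Its bound does not depend on the length of the segment. With Proposition~\ref{prop:rough}(i) on $[0,L]$ and $[\ell-2L,\ell]$, this shows that the intervals of type $1$ have bounded total weight.

Now let $J'$ have type $W\geq2$. By minimality, $F(L/2,\ell-L/2)>W/2$. Hence one of the following three cases occurs.
\begin{enumerate}
\item $F(L/2,L)>W/6$. Use Proposition~\ref{prop:gain} on $[L/2,2L]$ with $b=L$, and Lemma~\ref{lem:fast}(i) on $[2L,\ell-2L]$ with $f=0$.
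\item $F(L,\ell-2L)>W/6$. Use Lemma~\ref{lem:fast}(i) on $[L,\ell-2L]$ with $f=W/6$.
\item $F(\ell-2L,\ell-L/2)>W/6$. Use Lemma~\ref{lem:fast}(i) on $[L,\ell-2L]$ with $f=0$, and Proposition~\ref{prop:gain} on $[\ell-2L,\ell]$ with $b=\ell-L/2$.
\end{enumerate}
In each case at most two segments remain, each of length at most $2L$, and on them we use Proposition~\ref{prop:rough}(i). So the intervals of type $W$ have total weight at most $C2^{C\sqrt W-cW}$. The sum over $W$ converges, which proves \eqref{goal}.

The theorem is trivial for $\epsilon>2^{-3d}$. Otherwise let $\ell\geq0$ be the largest integer with $\epsilon\leq2^{-d(\ell+3)}$. Suppose that $t\in I$ and $\|h(t)v\|<\epsilon$ for some nonzero $v\in\Lambda$. A short dyadic interval $J\ni t$ then has $\psi_{\Z v}(J)\geq\ell+3$, so $\Psi(J)\geq\ell$ by Lemma~\ref{lem:heights}(a). Thus $t$ lies in the union of $\cS_\ell$. By \eqref{goal} this union has measure at most $C2^{-\ell}\leq C\epsilon^{1/d}$. \qed

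\section{Non-Divergence: Quotients of Lie Groups}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:poly}}

First let $p=1$, and put $h=\Ad\circ\,\phi$ and $\rho=\delta/\sqrt n$. By Proposition~\ref{prop:local}, $\Lambda_x$ is an $(M(n),\rho)$-local lattice for $h$. Since $\phi(s_0)x\in X_\delta$, every $\Delta\in\cA(\Lambda_x)$ has $\lambda_1(h(s_0)\Delta)\geq\delta$. By (G1), $\|h\Delta\|_\Omega\geq\rho^{\rank\Delta}$. Now $\phi(s)x\notin X_{\epsilon\delta}$ means that $\|h(s)v\|<\epsilon\delta$ for some nonzero $v\in\Lambda_x$. So Theorem~\ref{thm:local} gives Theorem~\ref{thm:poly} for $p=1$.

Theorem~\ref{thm:main} is the case $\phi(t)=u_t$, $\Omega=[0,T]$, $s_0=0$. Since $(\ad U)^n=0$, we may assume $d\leq n$, and then the constant depends only on $n$.

For general $p$ we use polar coordinates about $s_0$, as in the proof of the multivariate Remez inequality \cite{BG}. The exceptional set is relatively open in $\Omega$, hence measurable. Suppose a ray from $s_0$ meets $\Omega$ in a segment of length $R$. By the case $p=1$, the set $Y\subseteq[0,R]$ of exceptional radii has $|Y|\leq C\epsilon^{1/d}R$. Hence
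$$\int_Yr^{p-1}\,dr\leq C\epsilon^{1/d}R^p=pC\epsilon^{1/d}\int_0^Rr^{p-1}\,dr .$$
Integrating over the directions finishes the proof. \qed

\begin{remark}
The argument also applies to a single element $u\in G$ with $\Ad u$ unipotent. Put $h(t)=\exp(t\log\Ad u)$ and $b=\sup_{|t|\leq1}\|h(t)\|$. Then $\Lambda_x$ is an $(M(n),r_0/b)$-local lattice for $h$. If $u^jx\notin X_\eta$, then $h(t)\Lambda_x$ contains a nonzero vector shorter than $b\eta$ for all $t\in[j,j+1]$. By Theorem~\ref{thm:local}, the upper density of such $j\geq0$ tends to $0$ with $\eta$. In particular the injectivity radius at $u^jx$ cannot tend to zero.
\end{remark}

\subsection{Proof of Theorem \ref{thm:uniform}}

Put $h(t)=\Ad u_t$ and $\rho=\delta/C_*$, where $C_*\geq1$ is a large constant depending only on $n$. Suppose there is $T_0>0$ with $\|h\Delta\|_{[0,T_0]}\geq\rho^{\rank\Delta}$ for all $\Delta\in\cA(\Lambda_x)$. Then Theorem~\ref{thm:local} applies to $[0,T]$ for every $T\geq T_0$, and the first alternative holds.

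Otherwise there are $k\geq1$, times $T_i\to\infty$ and groups $\Delta_i\in\cA(\Lambda_x)$ of rank $k$ with $\|h\Delta_i\|_{[0,T_i]}<\rho^k$. The numbers $\lambda_1(\Delta_i)$ are bounded below, because $0$ is isolated in $\Lambda_x$. By (G1) and (G2), the $\Delta_i$ have bounded bases and covolumes bounded away from zero. Along a subsequence these bases converge to a basis of a discrete group $\Delta$ of rank $k$. Since $\Lambda_x$ is closed, $\Delta\in\cA(\Lambda_x)$. Moreover $\|h(t)\Delta\|\leq\rho^k$ for all $t\geq0$.

Call a nonzero subgroup of $\Delta$ \emph{fixed} if the wedge product of a basis is fixed by all $h(t)$. A nonconstant polynomial is unbounded on $[0,\infty)$. So $\Delta$ is fixed, and the covolume of a subgroup which is not fixed is unbounded along the flow. Only finitely many subgroups of $\Delta$ have covolume below a given bound. We can therefore choose a fixed subgroup $\Delta_0$ minimizing $\sigma=\|\Delta_0\|^{1/\rank\Delta_0}$, and $\sigma\leq\rho$.

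The finitely many subgroups $\Delta'$ of $\Delta_0$ with $\|\Delta'\|<\sigma^{\rank\Delta'}$ are not fixed. Hence for large $T$ all subgroups of $\Delta_0$ satisfy $\|h\Delta'\|_{[0,T]}\geq\sigma^{\rank\Delta'}$. Theorem~\ref{thm:KM} gives $t_*$ with $\lambda_1(h(t_*)\Delta_0)\geq c\sigma$. By (G2), $h(t_*)\Delta_0$ has a basis $\{v_i\}$ with $\|v_i\|\leq C\sigma$. Choosing $C_*>C$, we get $v_i\in\Lambda_{x'}\cap\mathfrak b_\delta$, where $x'=u_{t_*}x$.

By Lemma~\ref{lem:zass} the $v_i$ generate a nilpotent subalgebra $\mathfrak h$. It is invariant under $\Ad u_t$, since the span of $\Delta_0$ is. Let $\mathfrak l$ be the last nonzero term of its lower central series. Then $\mathfrak l$ is abelian and $\Ad u_t$-invariant, and it is spanned by the brackets $[v_{i_1},[\dots,v_{i_j}]]$ whose length $j$ is the nilpotency class. Each such bracket has norm less than $\delta$, because $\|\ad v_i\|\leq1/2$. It equals the corresponding group commutator in $(\mathfrak h,*)$, so it lies in $\Lambda_{x'}$.

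Thus $\mathfrak l\cap\Lambda_{x'}$ is a lattice in $\mathfrak l$ of covolume at most $\delta^{\dim\mathfrak l}$. Put $L=\exp\mathfrak l$. Then $L/(L\cap G_{x'})\cong\mathfrak l/(\mathfrak l\cap\Lambda_{x'})$ is compact, of volume at most $\delta^{\dim L}$. The group $L$ is closed, being the product of a compact set and a discrete subgroup. Finally $\Ad u_t$ is unipotent on $\mathfrak l$, so the volume is the same at all points of the orbit. \qed

\subsection{Proof of Proposition \ref{prop:sharp}}

A one-parameter subgroup which is not closed is dense in a torus. Hence the vectors $v\in\g$ for which $\exp(\R v)$ is closed are dense. Fix such a $v$ with $(\ad U)^dv\neq0$. There are $b_1,b_2>0$ such that $\|\Ad(u_t)v\|<b_1$ for $|t|\leq1$ and $\|\Ad(u_{-T})v\|\geq b_2T^d$ for large $T$. Given a small $\epsilon$, define $T$ by $\epsilon b_2T^d=b_1$, and put $v'=\Ad(u_{-T})v$.

The group $\exp(\R v')$ is an embedded line or circle. Choose a small $\sigma>0$, dividing the period in the case of a circle. Then $\Gamma=\exp(\Z\sigma v')$ is discrete, $\delta=\sigma\|v'\|$ is at most $r_0$, and $\Gamma\cap B_\delta=\{e\}$. So $x=e\Gamma$ lies in $X_\delta$. For $t\in[T-1,T]$ we have
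$$\|\Ad(u_t)\sigma v'\|<\sigma b_1\leq\epsilon\delta ,$$
and therefore $u_tx\notin X_{\epsilon\delta}$. The left side of \eqref{main} is thus at least $1=(b_2/b_1)^{1/d}\epsilon^{1/d}T$. \qed

\begin{remark}
The exponent is already attained with $\Gamma$ a fixed lattice and $\delta$ fixed. Let $X=\SL(2,\R)/\SL(2,\Z)$ and $u_t(a,b)=(a+tb,b)$, so that $d=2$. For small $\eta$, a unimodular lattice containing $(-1,\eta)$ as a primitive vector lies in a fixed compact set. For $t$ within $1$ of $T=1/\eta$, its image under $u_t$ contains a nonzero vector of length at most $2\eta$, and so has injectivity radius $O(\eta^2)$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BG} Yu.~A. Brudnyi and M.~I. Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973).

\bibitem{BZ} C.~D. Buenger and C. Zheng, \emph{Non-divergence of unipotent flows on quotients of rank one semisimple groups}, Ergodic Theory Dynam. Systems 37 (2017); arXiv:1408.2591.

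\bibitem{D79} S.~G. Dani, \emph{On invariant measures, minimal sets and a lemma of Margulis}, Invent. Math. 51 (1979).

\bibitem{D84} S.~G. Dani, \emph{On orbits of unipotent flows on homogeneous spaces}, Ergodic Theory Dynam. Systems 4 (1984).

\bibitem{D86} S.~G. Dani, \emph{On orbits of unipotent flows on homogeneous spaces, II}, Ergodic Theory Dynam. Systems 6 (1986).

\bibitem{EMM} A. Eskin, G.~A. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).

\bibitem{GLM} T. Gelander, A. Levit and G.~A. Margulis, \emph{Effective discreteness radius of stabilisers for stationary actions}, Michigan Math. J. 72 (2022); arXiv:2103.11875.

\bibitem{Gr} D. Grayson, \emph{Reduction theory using semistability}, Comment. Math. Helv. 59 (1984).

\bibitem{KaM} D. Kazhdan and G.~A. Margulis, \emph{A proof of Selberg's hypothesis}, Mat. Sb. 75 (1968).

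\bibitem{K} D. Kleinbock, \emph{An extension of quantitative nondivergence and applications to Diophantine exponents}, Trans. Amer. Math. Soc. 360 (2008); arXiv:math/0508517.

\bibitem{KM} D. Kleinbock and G.~A. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. 148 (1998); arXiv:math/9810036.

\bibitem{M} G.~A. Margulis, \emph{On the action of unipotent groups in the space of lattices}, Mat. Sb. 86 (1971).

\bibitem{R} M.~S. Raghunathan, \emph{Discrete Subgroups of Lie Groups}, Springer, 1972.

\bibitem{Rat} M. Ratner, \emph{On measure rigidity of unipotent subgroups of semisimple groups}, Acta Math. 165 (1990), 229--309.

\bibitem{S} N. de Saxc\'e, \emph{Non-divergence in the space of lattices}, Groups Geom. Dyn. 17 (2023).

\bibitem{Se} D. Segal, \emph{Polycyclic Groups}, Cambridge University Press, 1983.

\end{thebibliography}

\end{document}
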